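# The Poisson law for visits to small balls: two-fold mixing suffices, and so does hyperbolicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a $C^{1+\alpha}$ diffeomorphism of a closed manifold. We prove that visits to small balls around almost every point are asymptotically Poisson in two situations. The first is any SRB measure with sufficiently fast polynomial decay of two-fold correlations of smooth functions; zero exponents are allowed. In particular, exponential mixing of a smooth measure implies the Poisson law. The second is any ergodic hyperbolic measure of positive entropy that is SRB or an equilibrium state of a Hölder potential. Here no mixing, tail or annulus condition is assumed.

## 1. Introduction

Let $T$ be an invertible map preserving a probability measure $\mu$. For a set $B$ with $p=\mu(B)>0$, consider the point process
$$N_B(y)=\sum_{n\in\mathbb Z}1_B(T^ny)\,\delta_{np},\qquad y\sim\mu .$$
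A family of sets $B$ with $p\to0$ is *Poisson* if $N_B$ converges in distribution to the Poisson process of intensity one on $\mathbb R$. The $k$-th entry time then satisfies
$$\mu\big(\tau_B^k>t/p\big)\to e^{-t}\sum_{i<k}t^i/i!,$$
and the same limit holds for orbits started in $B$ [Z1].

Throughout, $f$ is a $C^{1+\alpha}$ diffeomorphism, $0<\alpha\le1$, of a closed smooth Riemannian manifold $M$ of dimension $d$, and $\mu$ is an ergodic invariant probability measure. We say that $\mu$ *obeys the Poisson law* if, for $\mu$-a.e. $x$, the balls $B(x,r)$ form a Poisson family as $r\to0$ through all radii. We call $\mu$ *SRB* if it has a positive Lyapunov exponent and absolutely continuous conditional measures on unstable manifolds. We call it *hyperbolic* if it has no zero exponent.

### Known results

The subject goes back to Doeblin and to Pitskel [Pi]. Haydn and Psiloyenis [HP] proved Poisson approximation for unions of cylinders, for $\phi$-mixing measures and on Young towers, under rate assumptions. See also [AV, HY]. For balls, the best results known to us fall into three groups.

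* **Systems with a tower.** Chazottes and Collet [CC] need exponential tails and one-dimensional unstable manifolds. Haydn and Wasilewska [HW] and Pène and Saussol [PS] allow polynomial tails, under a condition on thin annuli. Su and Bunimovich [SB] remove that condition, assuming polynomial tails, contraction bounds and a suitable first-return structure.
* **Systems with strong forms of mixing.** Dolgopyat [D] treats partially hyperbolic systems whose unstable leaves equidistribute quickly. Dolgopyat, Fayad and Liu [DFL] treat smooth measures that are exponentially mixing *of all orders*. Dolgopyat, Kanigowski and Rodriguez Hertz [DKR] proved that ordinary exponential mixing implies the Bernoulli property. They asked whether it implies exponential mixing of all orders, noting that this would give the Poisson law.
* **Gibbs measures.** Here thin annuli are the main obstacle. Pawelec, Urbański and Zdunik [PUZ] control them along all radii for conformal systems, and along a large set of radii otherwise.

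### New results

**Theorem A.** *Let $\mu$ be an ergodic SRB measure and let $s\ge1$ be an integer. There is $\kappa=\kappa(f,\mu,s)$ such that $\mu$ obeys the Poisson law provided that, for some $C$,*
$$|\operatorname{Cov}_\mu(\varphi,\varphi\circ f^n)|\le C\|\varphi\|_{C^s}^2\,n^{-\kappa}\qquad(\varphi\in C^\infty(M),\ n\ge1).\tag{1}$$
*In particular, superpolynomial decay of correlations suffices.*

**Corollary.** *If $f$ is exponentially mixing with respect to a smooth invariant measure, then that measure obeys the Poisson law.*

Indeed, such a measure has a positive exponent [DKR, Proposition 1.3]. It is then SRB by absolute continuity of the unstable lamination [BP].

**Theorem B.** *Let $\mu$ be ergodic and hyperbolic, with positive entropy. Suppose that $\mu$ is SRB, or is an equilibrium state of a Hölder function. Then $\mu$ obeys the Poisson law.*

This covers every ergodic SRB measure of a surface diffeomorphism, and every ergodic measure of maximal entropy of a surface diffeomorphism with positive entropy. It also covers all Gibbs measures of transitive Anosov diffeomorphisms in any dimension. To reach all radii we prove the following general fact.

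**Theorem C.** *Let $\mu$ be any ergodic measure of positive entropy, and let $a>0$. For $\mu$-a.e. $x$, as $r\to0$,*
$$\mu\big(B(x,r)\setminus B(x,r-e^{-r^{-a}})\big)=o\big(\mu(B(x,r))\big).$$

The proof of Theorem B also gives a result without rate assumptions in the symbolic setting of [HP].

**Theorem D.** *Consider a stationary, ergodic, non-periodic process with countable alphabet. Suppose that it is weak Bernoulli (for example, $\phi$-mixing at any rate), or that it is the itinerary process of the absolutely continuous invariant measure on a Young tower with integrable return time. Then for a.e. $\omega$ the cylinders $[\omega_0\dots\omega_{n-1}]$ form a Poisson family.*

Unlike several of the works above, we obtain no error terms and do not treat maps with singularities. We do not answer the question of [DKR] on multiple mixing.

### Method

For Theorem A we spread the indicator of a ball along the unstable direction. This produces a smooth function $\psi$ with small supremum and almost the same conditional expectation given the past. Because $\psi$ is small, two-fold correlations give it a law of large numbers before the time scale $1/\mu(B)$, and this forces the Poisson law. A related thinning idea, for cylinders, appears in the work of Downarowicz and Lacroix [DL].

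Other ideas that we borrow are the comparison of hitting and return distributions [HSV], the density-point treatment of short returns [PS], and the use of the ergodic theorem after a random delay in place of a mixing rate [Z2].

## 2. Preliminaries

### Balls

The Besicovitch differentiation theorem holds for every Borel probability measure on $M$. We use it directly and in the following form.

**(D)** Let $\pi:(X,\nu)\to(M,\mu)$ be measure preserving, and let $Y_1\supset Y_2\supset\cdots$ satisfy $\nu(Y_l)\to0$. Then for a.e. $x$ we have $\nu(Y_{l(r)}\mid\pi^{-1}B(x,r))\to0$ whenever $l(r)\to\infty$ as $r\to0$.

To see this, differentiate the functions $E[1_{Y_l}\mid\pi]$, which decrease to $0$ a.e. Typically $Y_l$ is the set where some almost surely eventual property fails at an index $\ge l$.

The next two lemmas are essentially known; see [BS] and [Sa, PS].

**Lemma 1.** *For a.e. $x$ and all small $r$,*
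$$\mu(B(x,r))\ge r^{d+1},\qquad \mu(B(x,6r))\le|\log r|^3\mu(B(x,r)).$$

*Proof.* The integral of $1/\mu(B(x,\rho))$ over a set of diameter less than $\rho$ is at most $1$. Covering by such sets, and using Fubini's theorem for the second bound, we get
$$\int\frac{d\mu(x)}{\mu(B(x,\rho))}\le C\rho^{-d},\qquad\int\frac{\mu(B(x,12\rho))}{\mu(B(x,\rho))}\,d\mu(x)\le C.$$
Apply Markov's inequality and Borel–Cantelli along $\rho=2^{-j}$. ∎

**Lemma 2.** *If $h_\mu(f)>0$, there is $a>0$ such that for a.e. $x$, with $B=B(x,r)$ and $L=\lceil r^{-a}\rceil$,*
$$L\mu(B)\to0,\qquad\mu\big(f^ny\in B\text{ for some }1\le|n|\le5L\ \big|\ B\big)\to0 .$$

*Proof.* Choose a finite partition $\mathcal P$ with $h_0=h_\mu(f,\mathcal P)>0$ and $\mu\{y:B(y,\varepsilon)\not\subset\mathcal P(y)\}=O(\varepsilon)$. It can be generated by finitely many small balls $B(z,\rho)$ whose radii are differentiability points of $\rho\mapsto\mu(B(z,\rho))$.

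By Borel–Cantelli, for a.e. $y$ there is $c(y)>0$ with $B(f^ny,c(y)e^{-n})\subset\mathcal P(f^ny)$ for all $n\ge0$. Since $f$ is Lipschitz, there is a constant $b$ such that $B(y,e^{-bn})$ lies in the $n$-cylinder of $y$ for large $n$. By the Ornstein–Weiss theorem [OW], the return time of $y$ to that cylinder eventually exceeds $e^{h_0n/2}$.

The same applies to $f^{-1}$. So there is $a>0$ such that, for a.e. $y$ and all small $r$, we have $d(f^ny,y)\ge2r$ for $1\le|n|\le r^{-2a}$. By (D), all but a proportion $o(1)$ of $B$ does not return to $B$ at these times. The non-returning part has $\lfloor r^{-2a}\rfloor$ disjoint images, so $\mu(B)=O(r^{2a})$. ∎

### Unstable partitions

Suppose $h_\mu(f)>0$. We use the following standard facts from [LS, LY]; see [Br] for the $C^{1+\alpha}$ case. There is a measurable partition $\xi$ with these properties.

**(U1)** The partitions $\xi_n=f^{-n}\xi$ become finer as $n$ increases. For a.e. $y$, the atom $\xi(y)$ is a relatively compact neighbourhood of $y$ in $W^u(y)$. There is $\chi>0$ such that $\operatorname{diam}f^{-n}(\xi(y))=O(e^{-3\chi n})$ for a.e. $y$.

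**(U2)** $H(\xi_1\mid\xi)=h_\mu(f)$.

Write $\mu_y$ for the conditional measure on $\xi(y)$, and $\mu_y^n=f^{-n}_*\mu_{f^ny}$ for the one on $\xi_n(y)$. By (U2) and ergodicity, for a.e. $y$ the measure $\mu_y$ is not a point mass, and $\mu^1_y\ll\mu_y$.

The constant in (U1) is uniform on some set of positive measure. Almost every orbit visits this set at a time in $[n/2,n]$ for all large $n$. Hence
$$\operatorname{diam}\xi_n(y)\le e^{-\chi n}\quad\text{for a.e. $y$ and all large }n.\tag{2}$$

Pesin theory provides $\beta\in(0,1]$ and countably many compact sets covering almost all of $M$, with the following properties. On each set, $E^u$ is $\beta$-Hölder, and the local unstable manifolds are $C^{1+\beta}$ discs of uniform size and bounded norm. Zero exponents are allowed; see [BP] and [DKR, §2].

If $\mu$ is SRB, then $h_\mu(f)$ is the sum of the positive exponents [LS], and the densities of the $\mu_y$ are positive and continuous along leaves [LY, §6.1]. By (U1), $\xi(y)$ agrees near $y$ with the local unstable manifold. By Egorov's theorem, almost all of $M$ is then covered by countably many compact *blocks* $\Lambda$, each contained in a chart, with the following property in any fixed smooth coordinates.

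**(F)** Let $y,y'\in\Lambda$ with $|y-y'|\le\ell$, where $\ell$ is small, and let $E=E^u(y')$. Inside the Euclidean ball of radius $\ell$ about $y$, the atom $\xi(y)$ coincides with the graph of a $C\ell^\beta$-Lipschitz map $E\to E^\perp$. In that ball, $\mu_y$ is a constant multiple of the lift of Lebesgue measure on $E$, up to a factor $1+o(1)$. The constant $C$ and the term $o(1)$, as $\ell\to0$, are uniform on $\Lambda$.

## 3. A criterion for Poisson convergence

Being Poisson is unaffected by replacing $T$ with $T^{-1}$. It is also unaffected by replacing $B$ with $B'\subset B$ when $\mu(B')/\mu(B)\to1$, because a visit to $B\setminus B'$ within time $O(1/p)$ has probability $o(1)$.

A *test function* is a function $h=v^2$, where $v:\mathbb R\to\mathbb R$ is Lipschitz with compact support. Put
$$X_n=1_B\circ T^n,\qquad Z_t=\exp\Big(-\sum_{n\ge1}h(t+np)X_n\Big).$$
We have $Z_t=\exp(-\|a_t\|_{\ell^2}^2)$, where $a_t=(v(t+np)X_n)_{n\ge1}$, and $\|a_t-a_{t-p}\|^2_{\ell^2}=O(p)$. Since $x\mapsto e^{-x^2}$ is Lipschitz,
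$$|Z_t-Z_{t-p}|\le C\sqrt p\quad\text{everywhere, for all }t.\tag{3}$$
Write $E_B$ for expectation conditioned on $B$.

**Lemma 3.** *Suppose that for each test function there are integers $J=J(B)\ge1$ with $Jp\to0$ and*
$$\sup_t\Big|\frac1J\sum_{j=0}^{J-1}E_BZ_{t-jp}-EZ_t\Big|\to0.\tag{4}$$
*Then the family is Poisson.*

*Proof.* Let $\Phi(t)=EZ_t$ and $\bar h=1-e^{-h}$. The identity $Z_{t-p}\circ T^{-1}=e^{-h(t)X_0}Z_t$ gives
$$\Phi(t-p)=\Phi(t)-p\,\bar h(t)\,E_BZ_t .$$
Add $J$ consecutive instances and put $\delta=Jp$. Since $\bar h$ is Lipschitz, (4) yields
$$\Phi(t-\delta)=(1-\delta\bar h(t))\Phi(t)+o(\delta)$$
uniformly in $t$.

To the right of the support of $h$ we have $\Phi=1$. At points of $p\mathbb Z$ to its left, $\Phi=Ee^{-N_B(h)}$ by stationarity. Iterating along $\delta\mathbb Z$ for $O(1/\delta)$ steps gives $Ee^{-N_B(h)}\to\exp(-\int\bar h)$.

Since $EN_B(I)\le|I|+p$ for intervals $I$, this extends by uniform approximation to all nonnegative $h\in C_c(\mathbb R)$. The limit is the Laplace functional of the Poisson process. ∎

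## 4. Proof of Theorem A

The geometric part of the proof uses no mixing.

**Proposition 4.** *Let $\mu$ be an ergodic SRB measure and let $\gamma=\beta/8$. For a.e. $x$ the following hold as $r\to0$, where $B=B(x,r)$ and $B^-=B(x,r-r^{1+\gamma})$.*

*(i) $\mu(B\setminus B^-)=o(\mu(B))$.*

*(ii) There are functions $\psi=\psi_r\in C^\infty(M)$ with*
$$0\le\psi\le r^{\beta/6},\qquad\|\psi\|_{C^s}=O(r^{-2s}),\qquad\big\|E[\psi-1_B\mid\xi]\big\|_{L^1(\mu)}=o(\mu(B)).$$

*Proof.* Fix a block $\Lambda$ and let $u=\dim E^u$.

**Step 1: proof of (i).** Let $x\in\Lambda$ be a density point satisfying Lemma 1. Use normal coordinates at $x$ and put $A=B\setminus B^-$.

Let $y\in A\cap\Lambda$ and $\Pi=y+E^u(y)$. By (F), the set $\xi(y)\cap B(x,2r)$ is a graph lying within $O(r^{1+\beta})$ of $\Pi$. Its projection to $\Pi$ contains a disc of radius $r/2$. The projection of $\xi(y)\cap A$ lies in
$$\{z\in\Pi:\ ||z|-r|\le2r^{1+\gamma}\}.$$
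This is a spherical shell in $\Pi$, with radii $0\le r_1\le r_2\le2r$ satisfying $r_2^2-r_1^2\le8r^{2+\gamma}$. So $r_2-r_1\le3r^{1+\gamma/2}$, and the shell has volume $O(r^{u+\gamma/2})$. Therefore
$$\mu_y(A)\le Cr^{\gamma/2}\mu_y(B(x,2r)).$$
Integrating over the atoms that meet $A\cap\Lambda$ gives $\mu(A\cap\Lambda)\le Cr^{\gamma/2}\mu(B(x,2r))$. This is $o(\mu(B))$ by Lemma 1. Also $\mu(B\setminus\Lambda)=o(\mu(B))$, which proves (i).

**Step 2: nested partitions into thin tubes.** Work in a fixed chart containing $\Lambda$. Put $\ell_k=2^{-k}$ and $w_k=\ell_k^{1+\beta/2}$. Translate the dyadic grid by a uniformly random vector in $[0,1]^d$, and let $Q_k(y)$ be the cube of side $\ell_k$ containing $y$. For $k\ge k_0$, all cubes meeting $\Lambda$ lie in the chart.

In each such cube $Q$ choose $y_Q\in\Lambda\cap Q$ and set $E_Q=E^u(y_Q)$. Cut $Q$ into *tubes* $Q\cap(E_Q+R)$, where $R$ runs through a randomly translated grid of cubes of side $w_k$ in $E_Q^\perp$. Let $\mathcal T_k$ be the finite partition of $M$ into these tubes and the remaining set. Put $\mathcal P_k=\bigvee_{j=k_0}^k\mathcal T_j$.

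A given $y\in\Lambda$ lies within $\ell_k/k^2$ of the boundary of its cube with probability $O(k^{-2})$. It lies within $w_k/k^2$ of the boundary of its set $E_Q+R$ with probability $O(k^{-2})$. By Fubini and Borel–Cantelli, we can fix the translations so that a.e. $y\in\Lambda$ lies on no boundary and has only finitely many of these events. For such $y$ and all large $k$:

* **(a)** $Q_k(y)$ contains the Euclidean ball of radius $\ell_k/k^2$ about $y$;
* **(b)** $\mathcal P_k(y)$ contains the Euclidean ball of radius $w_k/k^2$ about $y$;
* **(c)** $\xi(y)\cap Q_k(y)\subset\mathcal P_k(y)$.

For (b), note that $w_j/j^2$ decreases in $j$. For (c), property (F) places $\xi(y)\cap Q_j(y)$ within $C\ell_j^{1+\beta}$ of $y+E_{Q_j(y)}$, and $C\ell_j^{1+\beta}<w_j/j^2$ for large $j$. For each of the finitely many remaining $j$, we have $Q_k(y)\subset\mathcal T_j(y)$ once $k$ is large.

Choose a compact $\Lambda'\subset\Lambda$ on which (a)–(c) hold for all $k\ge k_1$. By martingale convergence, $\mu(\Lambda'\mid\mathcal P_k(y))\to1$ a.e. on $\Lambda'$. Choose $\Lambda''\subset\Lambda'$ on which this convergence is uniform. We can make $\mu(\Lambda\setminus\Lambda'')$ arbitrarily small. It therefore suffices to prove (ii) at a density point $x\in\Lambda''$ where (i) holds.

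**Step 3: the chance of being in $B$ is nearly constant in a tube.** Let $k$ be the largest integer with $\ell_k^{1+\beta/4}\ge r$. Write $\ell=\ell_k$, $w=w_k$, $Q=Q_k(x)$ and $E=E_Q$.

For small $r$, (a) gives $B\subset Q$. Moreover $B$ is convex in the chart, because the Euclidean Hessian of $d(x,\cdot)^2$ is positive definite near $x$. Put $G=B^-\cap\Lambda''$, so that $\mu(G)\sim\mu(B)$. Define
$$g(z)=1_Q(z)\frac{\mu_z(B)}{\mu_z(Q)},\qquad g_0(z)=1_Q(z)\frac{\mu_z(G)}{\mu_z(Q)} .$$
Then $E[g\mid\xi]=E[1_B\mid\xi]$ and $E[g_0\mid\xi]=E[1_G\mid\xi]$.

We claim that, uniformly in $y\in G$ and $z\in\Lambda'\cap\mathcal P_k(y)$,
$$g(z)=(1+o(1))\,\frac{\operatorname{vol}_u(B\cap(y+E))}{\operatorname{vol}_u(Q\cap(y+E))}.\tag{5}$$

Put the origin at $y$. The points $y$ and $z$ lie in the same tube. So by (F), the graph describing $\xi(z)$ stays within $Cw$ of $E$ over the projection of $Q$.

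Let $K\subset Q$ be convex and contain the ball of radius $\rho$ about $0$, and suppose $\varepsilon=2Cw/\rho<1$. By convexity, the $Cw$-neighbourhood of $(1-\varepsilon)K$ lies in $K$, and that of $K$ lies in $(1+\varepsilon)K$. Hence the projection of $\xi(z)\cap K$ to $E$ lies between $(1-\varepsilon)(K\cap E)$ and $(1+\varepsilon)(K\cap E)$.

For $K=Q$ we may take $\rho=\ell/k^2$, by (a). For $K=B$ we may take $\rho$ comparable to $r^{1+\gamma}$, since $y\in B^-$. In both cases $\varepsilon\to0$; in the second case this uses $(1+\beta/4)(1+\beta/8)<1+\beta/2$. Now (F) gives (5).

**Step 4: construction of $\psi$.** For each atom $P\in\mathcal P_k$ meeting $G$, put $c_P=\sup_{G\cap P}g$. Let $\psi_0=\sum c_P1_P$. By (5),
$$c_P\le C(rk^2/\ell)^u\le r^{\beta/6},\qquad g\ge(1-o(1))c_P\ \text{ on }P\cap\Lambda' .$$
Here we used $r/\ell=O(r^{\beta/5})$. Each such $P$ meets $\Lambda''$, so $\mu(\Lambda'\mid P)=1-o(1)$ uniformly. Consequently
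$$\int\psi_0\,d\mu\le(1+o(1))\sum c_P\,\mu(P\cap\Lambda')\le(1+o(1))\int g\,d\mu=(1+o(1))\mu(B).$$

On the other hand, $g_0\le\psi_0$. Indeed, if $g_0(z)>0$, then $\xi(z)$ contains some $y\in G$. By (c) we have $z\in\mathcal P_k(y)$, and so $g_0(z)\le g(z)=g(y)\le\psi_0(z)$.

Since $\int g_0\,d\mu=\mu(G)\sim\mu(B)$, it follows that $\|\psi_0-g_0\|_1=o(\mu(B))$. Therefore $\|E[\psi_0-1_B\mid\xi]\|_1=o(\mu(B))$.

It remains to smooth $\psi_0$. Put $\delta=w/k^2$, which exceeds $r^2$ for small $r$. Let $P^\circ$ be the set of points at distance at least $\delta/2$ from the complement of $P$. Let $\psi$ be the convolution of $\sum c_P1_{P^\circ}$ with a standard mollifier of radius $\delta/4$. Then $0\le\psi\le\psi_0$ and $\|\psi\|_{C^s}=O(\delta^{-s})$. By (b), $\psi=\psi_0$ on $\Lambda'$, so
$$\|\psi-\psi_0\|_1\le\sum c_P\,\mu(P\setminus\Lambda')=o(\mu(B)).\qquad∎$$

**Proof of Theorem A.** Take $\kappa=1+12(4s+d+2)/\beta$. Let $x$ be typical and let $L$ be as in Lemma 2. Put
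$$B'=\{y:\mu^L_y(B(x,r))=1\}.$$
This set is $\xi_L$-measurable and is contained in $B(x,r)$ mod $0$. By (2), (D) and Proposition 4(i), we have $p:=\mu(B')\sim\mu(B(x,r))$. It suffices to verify (4) for the sets $B'$ and the map $T=f^{-1}$.

*A law of large numbers.* Let $\psi$ be given by Proposition 4, so that $\int\psi\,d\mu\sim p$. For $n\le r^{-\beta/12}$ use
$$|\operatorname{Cov}(\psi,\psi\circ f^n)|\le\int\psi^2d\mu=O(p\,r^{\beta/6}),$$
and for larger $n$ use (1). With Lemma 1 this gives
$$\sum_{n\ge0}|\operatorname{Cov}(\psi,\psi\circ f^n)|=O\big(p\,r^{\beta/12}+r^{-4s+\beta(\kappa-1)/12}\big)=O(p\,r^{\beta/12}).$$
Put $J=\lceil r^{\beta/24}/p\rceil$ and
$$S=\frac1{Jp}\sum_{j=0}^{J-1}\psi\circ f^j .$$
Then $Jp\to0$, $ES\to1$ and $\operatorname{Var}S=O(r^{\beta/24})$. Hence $\|S-1\|_1\to0$.

*Replacing the ball by $\psi$.* For $n\ge L$, the variable $X_n=1_{B'}\circ f^{-n}$ is $\xi$-measurable. So is
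$$Z_t^*=\exp\Big(-\sum_{n>L}h(t+np)X_n\Big).$$
Lemma 2 and then Proposition 4(ii) give, uniformly in $t$,
$$E[1_{B'}Z_t]=E[1_{B'}Z_t^*]+o(p)=E[\psi Z^*_t]+o(p).$$

Let $V$ be the event that $X_n=1$ for some $|n|\le L+J$. Then $\mu(V)\le(2L+2J+1)p\to0$. For $0\le j<J$, the function
$$Z^*_{t-jp}\circ f^j=\exp\Big(-\sum_{n>L-j}h(t+np)X_n\Big)$$
equals $Z_t$ outside $V$. By invariance of $\mu$,
$$\frac1J\sum_{j<J}E_{B'}Z_{t-jp}=\frac1{Jp}\sum_{j<J}E\big[(\psi\circ f^j)(Z^*_{t-jp}\circ f^j)\big]+o(1)=E[SZ_t]+O(E[S1_V])+o(1).$$
Since $S\to1$ in $L^1$, the right side is $EZ_t+o(1)$ uniformly in $t$. This is (4). ∎

## 5. Proof of Theorem C

In this section $\mu$ is any ergodic measure of positive entropy. We first find a direction in which the measures $\mu^n_y$ are spread out. This shows that hypersurfaces transverse to that direction carry little mass. We then apply this fact twice, once to the centre of a sphere and once to the points on it.

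Call $q\in C^2(M)$ *admissible* if $\|q\|_{C^2}\le C_0$. Fix $C_0$ so large that, for all $y$ and all unit vectors $\eta\in T_yM$, the functions $\frac12d(y,\cdot)^2$ and $\langle\exp_y^{-1}(\cdot),\eta\rangle$ agree with admissible functions on a ball of fixed radius about $y$.

**Lemma 5.** *There are $\lambda,c>0$, $\varepsilon\in(0,1)$, a set $\Gamma$ of positive measure and a measurable unit vector field $\eta$ with the following property. For a.e. $y$ and all large $n$ with $f^ny\in\Gamma$, every admissible $q$ with $|dq_y(\eta(y))|\ge e^{-cn}$ satisfies*
$$\mu^n_y\{y':|q(y')-q(y)|\ge e^{-2\lambda n}\}\ge\varepsilon .$$

*Proof.* For typical $z$ and large $n$, define
$$\Delta^z_n(z')=\exp^{-1}_{f^{-n}z}(f^{-n}z'),\qquad z'\in\xi(z).$$
Norms of functions of $z'$ are taken in $L^\infty(\mu_z)$. Put
$$\lambda(z)=-\limsup_n\tfrac1n\log\|\Delta_n^z\|.$$
This is positive by (U1). It is finite because $f$ is Lipschitz and $\mu_z\ne\delta_z$.

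We have $\Delta^{fz}_{n+1}\circ f=\Delta^z_n$ on $\xi_1(z)$, and $\mu_z^1\ll\mu_z$. So $\lambda(fz)\ge\lambda(z)$, and by ergodicity $\lambda(z)$ is a.e. equal to a constant $\lambda$.

*Linearization, by Perron's method.* Write $\Delta_{n+1}=Df^{-1}\Delta_n+R_n$, where
$$\|R_n\|\le C\|\Delta_n\|^{1+\alpha}\le e^{-(1+\alpha)\lambda n+o(n)}.$$
The functions $W_n=Df^n\Delta_n$ take values in $T_zM$ and satisfy $W_{n+1}-W_n=Df^{n+1}R_n$. Let $W^i_n$ be the component of $W_n$ in the Oseledets space with exponent $\lambda_i$. Oseledets' theorem, including the subexponential bound on angles, gives
$$\|W^i_{n+1}-W^i_n\|\le e^{(\lambda_i-(1+\alpha)\lambda)n+o(n)}.$$
Put $v^i=\lim_nW_n^i$ if $\lambda_i<(1+\alpha)\lambda$, and $v^i=0$ otherwise. In either case, summation bounds $\|W^i_n-v^i\|$ by an expression of the same form. Thus
$$\Big\|\Delta_n-\sum_iDf^{-n}v^i\Big\|\le e^{-(1+\alpha)\lambda n+o(n)}.$$

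By the definition of $\lambda$, some $v^i$ is nonzero, and the least exponent with $v^i\ne0$ equals $\lambda$. Call the corresponding function $v_z$. For a small constant $c\in(0,\lambda/5)$, depending only on $\alpha$ and the exponents, we get for all large $n$
$$\|\Delta^z_n-Df^{-n}v_z\|\le e^{-(\lambda+3c)n},\qquad\|\Delta^z_n\|\le e^{-(\lambda-c)n}.\tag{6}$$

*An invariant bundle.* Let $V(z)\ne\{0\}$ be the span of the essential range of $v_z$. It lies in the Oseledets space with exponent $\lambda$. Among functions with values in that space, (6) determines $v_z$ uniquely. Hence $v_{fz}\circ f=Df\,v_z$ holds $\mu^1_z$-a.e., and so $V(fz)\subset Df\,V(z)$. By ergodicity $\dim V$ is constant, so equality holds. Choose a measurable unit vector $\eta(y)\in V(y)$.

The map $\zeta\mapsto\int|\zeta(v_z)|\,d\mu_z$ is a norm on the dual space $V(z)^*$, and $v_z$ is bounded. So for some $\varepsilon\in(0,1)$, depending on $z$,
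$$\mu_z\{|\zeta(v_z)|\ge\varepsilon\|\zeta\|\}\ge\varepsilon\qquad\text{for all }\zeta\in V(z)^*.\tag{7}$$
Let $\Gamma$ be a set of positive measure on which (7) holds with a common $\varepsilon$, and (6) holds from a common index on.

*Conclusion.* Suppose $z=f^ny\in\Gamma$, and put $\zeta=dq_y\circ Df^{-n}|_{V(z)}$. For large $n$ we have $|Df^n\eta(y)|\le e^{(\lambda+c)n}$, so $\|\zeta\|\ge e^{-(\lambda+2c)n}$. Taylor's formula, (6) and $5c<\lambda$ give
$$q(f^{-n}z')-q(y)=\zeta(v_z(z'))+O(e^{-(\lambda+3c)n}).$$
On the set in (7), the absolute value of this exceeds $e^{-2\lambda n}$ for large $n$. ∎

Fix a compact set $\Lambda$, of measure arbitrarily close to $1$, on which $\eta$ is continuous and the following hold for all $y\in\Lambda$ and all $n\ge n_0$:

* the conclusion of Lemma 5;
* the bound (2);
* $f^jy\in\Gamma$ for some $j\in[n,2n]$.

**Lemma 6.** *There is $\theta>0$ such that the following holds for all large integers $N$. Let $q$ be admissible, let $t\in\mathbb R$, and let $S\subset\Lambda$ be a Borel set on which*
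$$|q-t|\le e^{-N^2},\qquad|dq(\eta)|\ge e^{-cN}.$$
*Then $\mu(S)\le N^{-\theta}\mu(S^+)$, where $S^+$ is the closed $e^{-\chi N}$-neighbourhood of $S$.*

*Proof.* Let $S_n$ be the union of the atoms of $\xi_n$ that meet $S$. For a Borel version of $\xi$, these sets are analytic and hence measurable. They decrease in $n$ and contain $S$, and $S_N\subset S^+$.

Fix an integer $b\ge2$ with $b\chi\ge5\lambda$. We claim that
$$\mu(S_{bn})\le(1-\varepsilon)\mu(S_n)\qquad\text{for }N\le n\le N^2/(5\lambda).\tag{8}$$

Let $z\in S_{bn}$. Choose $y\in S\cap\xi_{bn}(z)$ and $j\in[n,2n]$ with $f^jy\in\Gamma$. Everywhere on $S_{bn}$ we have
$$|q-q(y)|\le2e^{-N^2}+C_0e^{-\chi bn}<e^{-4\lambda n}\le e^{-2\lambda j}.$$
By Lemma 5, $\mu_z^j(S_{bn})=\mu^j_y(S_{bn})\le1-\varepsilon$.

Let $U_j$ be the set of $z\in S_n$ for which $j$ is the least index in $[n,2n]$ with $\mu^j_z(S_{bn})\le1-\varepsilon$. The sets $U_j$ are disjoint and cover $S_{bn}$, and $U_j$ is $\xi_j$-measurable. So $\mu(S_{bn}\cap U_j)\le(1-\varepsilon)\mu(U_j)$. Summing over $j$ gives (8).

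Now apply (8) with $n=N,bN,b^2N,\dots$. This can be done at least $\log_b(N/(5\lambda))$ times, which proves the lemma. ∎

**Proof of Theorem C.** Let $R$ run through small negative powers of $2$, and put $N=\lfloor R^{-a/6}\rfloor$. For nearby $x,y\in\Lambda$ define
$$q_y(x)=\langle\exp_y^{-1}x,\eta(y)\rangle,\qquad W_R(x)=\{y\in\Lambda\cap B(x,R):|q_y(x)|\le e^{-N^2}\}.$$
Thus $W_R(x)$ consists of the points where $\eta$ is almost tangent to a sphere centred at $x$.

*Tangencies are rare.* Fix $y\in\Lambda$. Since $\eta$ is uniformly continuous on $\Lambda$, for small $R$ the derivative of $q_y$ in the direction $\eta(x)$ is at least $1/2$ at every $x\in\Lambda\cap B(y,R)$. Lemma 6 gives
$$\mu\{x\in\Lambda:y\in W_R(x)\}\le N^{-\theta}\mu(B(y,2R)).$$
If $y\in W_R(x)$, then $B(y,2R)\subset B(x,3R)$. So by Fubini's theorem,
$$\int_\Lambda\frac{\mu(W_R(x))}{\mu(B(x,3R))}\,d\mu(x)\le N^{-\theta}.$$
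By Borel–Cantelli, for a.e. $x\in\Lambda$ and all small $R$,
$$\mu(W_R(x))\le N^{-\theta/2}\mu(B(x,3R)).$$

*The rest of the annulus.* Let $R/2<r\le R$, and let $A$ be the annulus in the theorem. Take $q=\frac12d(x,\cdot)^2$. Its derivative at $y$ in the direction $\eta(y)$ is $-q_y(x)$. On $S=(A\cap\Lambda)\setminus W_R(x)$ we therefore have
$$|q-r^2/2|\le e^{-N^6},\qquad|dq(\eta)|\ge e^{-N^2}\ge e^{-cN^3}.$$
Lemma 6, with $N^3$ in place of $N$, gives $\mu(S)\le N^{-3\theta}\mu(B(x,2R))$.

Together these bounds give $\mu(A\cap\Lambda)\le2N^{-\theta/2}\mu(B(x,6r))$, which is $o(\mu(B(x,r)))$ by Lemma 1. At density points of $\Lambda$ we also have $\mu(A\setminus\Lambda)=o(\mu(B(x,r)))$. Since $\mu(\Lambda)$ is arbitrarily close to $1$, the theorem follows. ∎

## 6. Proofs of Theorems B and D

Let $\nu$ be an ergodic measure for the two-sided shift $T$ on a countable alphabet. Put $\mathcal F_j=\sigma(\omega_i:i\le j)$ and $\mathcal G=\sigma(\omega_i:i\ge1)$. Using regular conditional probabilities, define
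$$b_m(\omega)=\sup_\varphi\Big|\frac1m\sum_{i=0}^{m-1}E[\varphi\circ T^i\mid\mathcal F_0](\omega)-E\varphi\Big|,$$
where $\varphi$ ranges over $\mathcal G$-measurable functions with values in $[0,1]$. We will use only the condition
$$Eb_m\to0.\tag{W}$$

The weak Bernoulli property ($\beta$-mixing) implies (W), since $Eb_m$ is at most the average of the first $m$ mixing coefficients. So does the following property.

**(AC)** For a.e. $\omega$, the conditional law on $\mathcal G$ given $\mathcal F_0$ is absolutely continuous with respect to $\nu|_{\mathcal G}$.

Indeed, let $\rho_\omega$ be the density. By the mean ergodic theorem,
$$b_m(\omega)\le\Big\|\frac1m\sum_{i<m}\rho_\omega\circ T^{-i}-1\Big\|_{L^1(\nu)}\to0.$$

Let $\mathcal H$ be the countable family of those sets $\{b_m\le1/k\}$, $m,k\ge1$, that have positive measure.

**Proposition 7.** *Assume (W). Consider a family of sets $B\in\sigma(\omega_i:|i|\le L)$, where $L=L(B)\to\infty$ and $L\nu(B)\to0$. Suppose that*

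*(i) $\nu(T^n\omega\in B\text{ for some }1\le n\le5L\mid B)\to0$;*

*(ii) $\nu(T^j\omega\notin H\text{ for all }L\le j\le2L\mid B)\to0$ for each $H\in\mathcal H$.*

*Then the family is Poisson.*

*Proof.* We verify (4) with $J=1$. Given $k$, use (W) to choose $m$ such that $H=\{b_m\le1/k\}$ has positive measure. Put
$$Z^*_t=\exp\Big(-\sum_{n>4L}h(t+np)X_n\Big),\qquad\bar Z_t=\frac1m\sum_{i<m}Z_t^*\circ T^i .$$
If $L\ge m$ and $X_1=\dots=X_{5L}=0$, then $Z^*_t\circ T^i=Z_{t-ip}$ for $i<m$. By (3), on this event $|\bar Z_t-Z_t|\le Cm\sqrt p$. The event has probability $1-o(1)$ under both $\nu$ and $\nu(\cdot\mid B)$. So it suffices to compare $E_B\bar Z_t$ with $E\bar Z_t$.

For $L\le j\le2L$, let $D_j$ be the set of $\omega\in B$ whose first visit to $H$ at a time $\ge L$ occurs at time $j$. These sets are disjoint, and $D_j\in\mathcal F_j$. By (ii), they cover all but a proportion $o(1)$ of $B$.

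The function $Z_t^*$ depends only on coordinates greater than $3L$. It therefore has the form $\varphi\circ T^j$ with $\varphi$ measurable with respect to $\mathcal G$. Hence on $D_j$,
$$\big|E[\bar Z_t\mid\mathcal F_j]-E\bar Z_t\big|\le b_m\circ T^j\le1/k.$$
Integrating over the sets $D_j$ gives $|E_B\bar Z_t-E\bar Z_t|\le1/k+o(1)$, uniformly in $t$. Since $k$ is arbitrary, (4) follows. ∎

By Birkhoff's theorem, for each $H\in\mathcal H$,
$$\text{a.e. orbit visits $H$ during $[L,2L]$ for all large $L$.}\tag{9}$$

**Proof of Theorem B.** We use the coding of Sarig [S2] and, in arbitrary dimension, Ben Ovadia [BO]; see also [BCS]. It provides a two-sided countable Markov shift $\Sigma$ and a Hölder map $\pi:\Sigma\to M$ with $\pi\circ T=f\circ\pi$, such that:

* $\mu=\pi_*\nu$ for some ergodic measure $\nu$;
* every ergodic measure on $\Sigma$ projects to a hyperbolic measure with the same entropy;
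* the unstable spaces of these measures are given by a single Hölder map $\omega\mapsto E^u(\omega)\subset T_{\pi\omega}M$.

Thus Hölder potentials, and also the potential $-\log|\det Df|_{E^u}|$, lift to bounded Hölder functions on $\Sigma$. The measure $\nu$ is an equilibrium measure for the relevant lift, with finite pressure. In the SRB case this follows from Ruelle's inequality and the entropy formula. Being ergodic, $\nu$ is carried by a transitive component of $\Sigma$.

Suppose first that this component is mixing. Sarig [S1, §3, Corollary 3.2], building on Buzzi and Sarig [BuS], shows that for all words $\mathbf a,\mathbf c$,
$$\nu[\mathbf a\mathbf c]\le C\,\nu[\mathbf a]\,\nu[\mathbf c],$$
where $C$ depends only on the last symbol of $\mathbf a$. Letting $\mathbf a$ extend into the past gives (AC), by martingale convergence. If the component is periodic, apply the same result to the appropriate power of $T$ on each cyclic class, as in [S1, §4]. This again gives (AC). Hence (W) holds.

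Let $x$ be typical and let $L=\lceil r^{-a}\rceil$ be as in Lemma 2. Let $B'$ be the union of the cylinders of $\Sigma$ on the coordinates $[-L,L]$ that are contained in $\pi^{-1}B(x,r)$.

Since $\pi$ is Hölder, the image of any cylinder on these coordinates has diameter at most $Ce^{-c'L}$, for some $c'>0$. For small $r$ this is less than $e^{-r^{-a/2}}$. Theorem C therefore gives $\nu(B')\sim\mu(B(x,r))$.

Lemma 2 now gives $L\nu(B')\to0$ and hypothesis (i) of Proposition 7. Hypothesis (ii) follows from (9) and (D). So the sets $B'$ form a Poisson family, and hence so do the sets $\pi^{-1}B(x,r)$. Their visit processes have the same laws as those of the balls $B(x,r)$. ∎

**Proof of Theorem D.** Pass to the two-sided process. On a Young tower, distortion is bounded and the invariant density is bounded above and below [Y]. This gives
$$\nu[\mathbf a\mathbf c]\le C\,\nu[\mathbf a]\,\nu[\mathbf c]/\nu[a_0],$$
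where $a_0$ is the last symbol of $\mathbf a$. So (AC) holds. Thus (W) holds in both cases of the theorem.

Some partition $\{[a],[a]^c\}$ has positive entropy. Otherwise the past would determine the future. The averaged conditional law in the definition of $b_m$ would then have finite support. Since $\nu|_{\mathcal G}$ is non-atomic, this would give $b_m=1$, contradicting (W).

By [OW], there is therefore $c>0$ such that, for a.e. $\omega$, the return time of $\omega$ to its own $n$-cylinder exceeds $e^{cn}$ for large $n$.

By martingale convergence, (D) holds with cylinders in place of balls. Take $L=n$. As in Lemma 2, we obtain $L\nu(B)\to0$ and hypothesis (i) of Proposition 7. Hypothesis (ii) follows from (9). ∎

## 7. Positive entropy alone is not enough

The mixing assumption in Theorem A and the hyperbolicity assumption in Theorem B cannot simply be dropped.

Let $f$ be the product of a hyperbolic automorphism of $\mathbb T^2$ with the circle rotation by an irrational $\vartheta$ such that $\|q\vartheta\|\le q^{-10}$ for infinitely many integers $q$. Volume on $\mathbb T^3$ is an ergodic SRB measure.

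For such $q$ take $r=q^{-2}$. During time $t/\mu(B(x,r))=O(q^6)$, the circle coordinate of an orbit stays within $O(q^{-5})$ of its first $q$ positions. So the probability of visiting $B(x,r)$ in this time is $O(qr)\to0$, and the Poisson limit fails at every $x$.
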